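\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype,cite}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\large\bfseries}{\thesubsection}{0.5em}{}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)},ref=(\arabic*),leftmargin=*,itemsep=.3em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\EE}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title{Random-Cluster Dynamics \\ {\large in} \\ Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

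\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a graph with $m$ edges, and consider the random-cluster model on $\Gamma$ with cluster weight $q$. Guo and Jerrum showed that its heat-bath dynamics mixes in polynomial time when $q=2$. For $q>2$ the model is \#BIS-hard to approximate on general graphs, and the planar case has remained open. In this paper, we prove that for every planar graph, every $1\le q\le4$ and all edge probabilities, the heat-bath dynamics has relaxation time at most
\[4m^3.\]
Consequently the Swendsen--Wang dynamics for the three-state and four-state Potts models has polynomial relaxation time on every planar graph at every temperature. We also obtain a fully polynomial randomized approximation scheme for the Tutte polynomial of a planar graph whenever $x,y>1$ and $1\le(x-1)(y-1)\le4$. The proof smooths the vertices of the medial graph one at a time, and controls the process by counting orientations with two sources and two sinks.
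\end{abstract}

\section{Introduction}

Let $\Gamma=(V,E)$ be a graph with $m\ge1$ edges, where loops and parallel edges are allowed. A {\em configuration} is a set $\omega\subseteq E$. The edges in $\omega$ are {\em open}, the others are {\em closed}, and $k(\omega)$ is the number of components of $(V,\omega)$. Given $q>0$ and {\em edge probabilities} $p_e\in(0,1)$, the {\em random-cluster measure} is
\[
 \varphi(\omega)=\frac1Z\,q^{k(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e),
\]
and the normalizing constant $Z$ is the {\em partition function}. A step of the {\em heat-bath dynamics} picks a uniformly random edge and resamples its state from $\varphi$, given the states of the other edges. The {\em relaxation time} of a reversible chain is the reciprocal of its spectral gap. Its {\em mixing time} $t_{\rm mix}(\delta)$ is the number of steps needed to come within total variation distance $\delta$ of equilibrium from the worst initial state.

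The model was introduced by Fortuin and Kasteleyn~\cite{FK72} -- see Grimmett~\cite{Gri06} for a general account. It is percolation when $q=1$, and for integers $q\ge2$ it represents the ferromagnetic $q$-state Potts model. When all the $p_e$ are equal, $Z$ is an evaluation of the Tutte polynomial, up to an explicit factor. Approximation algorithms valid for all graphs were given by Jerrum and Sinclair~\cite{JS93} for $q=2$, and by Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV24} for $q\le1$. For each $q>2$, Goldberg and Jerrum~\cite{GJ12} showed that approximating $Z$ is as hard as approximately counting independent sets in bipartite graphs. Their reduction uses nonplanar graphs. On the square lattice the critical value of $q$ is four: the phase transition is continuous for $1\le q\le4$ and discontinuous for $q>4$ -- see Duminil-Copin, Sidoravicius and Tassion~\cite{DST17} and Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion~\cite{DGHMT21}. In this paper, we show that sampling and approximate counting take polynomial time on all planar graphs throughout the range $1\le q\le4$.

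\subsection{Mixing times.}
Guo and Jerrum~\cite{GuJ18} proved that for $q=2$ the heat-bath dynamics and the Swendsen--Wang dynamics~\cite{SW87} mix in polynomial time on every graph. Gore and Jerrum~\cite{GoJ99} showed that the latter can be slow on complete graphs when $q\ge3$. In the $L\times L$ box of the square lattice, Blanca and Sinclair~\cite{BS17} determined the order of the mixing time away from the critical point, and Blanca, Gheissari and Vigoda~\cite{BGV20} gave polynomial bounds there for all planar boundary conditions. At the critical point, Gheissari and Lubetzky~\cite{GL18,GL20} obtained a polynomial bound for $q=3$, and the bound $L^{O(\log L)}$ for $1<q\le4$ under standard boundary conditions. These lattice results rest on decay of correlations or on crossing estimates, which are not available in an arbitrary planar graph.

For a real function $f$ of the configuration, let $\Var_ef$ be its conditional variance given the states of all edges other than $e$, and put
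\begin{equation}\label{eq:dirichlet}
 \cE(f):=\sum_{e\in E}\EE(\Var_ef).
\end{equation}

\begin{theorem}\label{thm:main}
Let $1\le q\le4$, and let $\Gamma$ be a planar graph with $m$ edges and arbitrary edge probabilities. Then for every real function $f$ of the configuration,
\[
 \Var f\le4m^2\cdot\cE(f).
\]
\end{theorem}

We make no assumption on the degrees or the geometry of $\Gamma$, and the constant does not depend on the edge probabilities.

\begin{corollary}\label{cor:mixing}
Under the hypotheses of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item The heat-bath dynamics has relaxation time at most $4m^3$, and
\[t_{\rm mix}(\delta)=O\bigl(m^4+m^3\log(1/\delta)\bigr),\]
with an absolute implied constant.
\item For $q\in\{2,3,4\}$, the Swendsen--Wang dynamics has relaxation time at most $4qm^3$.
\end{enumerate}
\end{corollary}

Some upper limit on $q$ is necessary. For large $q$, Gheissari and Lubetzky~\cite{GL18b} found an exponential lower bound in a critical square box with two opposite sides wired together, which is a planar graph. On the torus they obtained such a bound for every $q>4$~\cite{GL18}. We expect that four is the exact threshold for planar graphs.

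\begin{conjecture}\label{conj:sharp}
For each $q>4$ there are a constant $c>0$ and arbitrarily large planar graphs on which, for suitable edge probabilities, the heat-bath dynamics has relaxation time at least $\exp(c\sqrt m)$.
\end{conjecture}

\subsection{Approximate counting.}
Write $T_\Gamma(x,y)$ for the Tutte polynomial. For $x,y>1$ it corresponds to the cluster weight $q=(x-1)(y-1)$. Vertigan~\cite{Ver05} showed that exact evaluation at such a point is $\#\mathrm P$-hard for planar graphs unless $q\in\{1,2\}$. Welsh~\cite{Wel94} asked whether there is a fully polynomial randomized approximation scheme (FPRAS) throughout the quadrant $x,y\ge1$. Goldberg and Jerrum~\cite{GJ12b} proved that approximation is hard for planar graphs in several other regions of the plane, and their results leave this quadrant open. We answer the planar question up to the hyperbola $q=4$.

\begin{corollary}\label{cor:fpras}
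For each rational $q$ with $1\le q\le4$ there is an FPRAS for the random-cluster partition function of a planar graph with rational edge probabilities. In particular, there is an FPRAS for $T_\Gamma(x,y)$ on planar graphs at every rational point with $x,y>1$ and $1\le(x-1)(y-1)\le4$.
\end{corollary}

The range $q\le1$ is covered by~\cite{ALOV24}. When $q=4$, the correspondence of Baxter, Kelland and Wu~\cite{BKW76} expresses $Z$ as a six-vertex partition function with nonnegative weights. That case is therefore also within reach of the recent algorithms for common bases of two matroids, due to OpenAI~\cite{OAI26} and to Chen and Liu~\cite{CL26}. For $q<4$ the six-vertex weights are in general complex. We know of no earlier FPRAS for all planar graphs at any $q$ with $2<q<4$, and in particular none for the three-state Potts model.

\subsection{Circuit partitions.}
We deduce Theorem~\ref{thm:main} from a statement about $4$-regular graphs. Let $G$ be such a graph on $n$ vertices, again allowing loops and parallel edges. A {\em pairing} at a vertex $w$ is one of the three ways to split its four half-edges into two pairs, and these pairs are called {\em transitions}. A choice $P=(P_w)$ of a pairing at every vertex splits the edges into closed trails, which we call {\em circuits}. Let $X(P)$ be their number. Given $N>0$ and a probability distribution $\lambda_w$ on the pairings at each vertex $w$, define
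\begin{equation}\label{eq:mu}
 \mu(P)\ \propto\ N^{X(P)}\prod_w\lambda_w(P_w).
\end{equation}
We allow $\lambda_w$ to take the value zero. The model is {\em planar} if $G$ is the medial graph of a connected plane graph and each $\lambda_w$ vanishes on the pairing whose transitions cross. It is then a random-cluster model with $q=N^2$ (Section~\ref{subsec:medial}). As in \eqref{eq:dirichlet}, we write $\cE(f)=\sum_w\EE(\Var_wf)$, where $\Var_w$ is the conditional variance given all pairings other than $P_w$.

\begin{theorem}\label{thm:circuits}
Let $G$ be a $4$-regular graph on $n$ vertices. Suppose that either $N=2$, or the model is planar and $1\le N\le2$. Then under the measure \eqref{eq:mu}, every real function $f$ satisfies
\[
 \Var f\le4n^2\cdot\cE(f).
\]
\end{theorem}

Our starting point is the method of Srimani, Verstra\"ete and Yang~\cite{SVY26} for counting Eulerian orientations. They use the circuit-partition identity of Lieb and Wu~\cite{LW72} and Las Vergnas~\cite{LV83}, which reads $2^{X(P)}$ as a number of orientations. They then {\em smooth} one vertex at a time, replacing it by a random pairing, and follow the expected value of a weighted sum over cycles. Here we smooth the vertices in the order in which one circuit meets them, and we place a real weight on each vertex as it is smoothed. The quantity we follow is a product of two sums of these weights, taken along two trails. A circuit-partition identity with sources and sinks shows that its off-diagonal terms, suitably reweighted, have mean zero.

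The idea of building a flow by successive corrections, each restoring a mean of zero, and bounding its energy by a quadratic form comes from the transport argument of OpenAI~\cite{OAI26}. It is also related to the Bochner method of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP06}. The argument in~\cite{OAI26} relies on Lorentzian polynomials, which we do not use. Exploring an interface and comparing the two pairings at a vertex on it is familiar from Smirnov's work~\cite{Smi10}. The step that takes us from $N=2$ to all $1\le N\le2$ is that, in this order of smoothing, the sign of each weight is determined by the state of its edge (Lemma~\ref{lem:signs}).

\subsection{Explicit examples.}
The $L\times L$ box of the square lattice has fewer than $2L^2$ edges, and it stays planar when its boundary vertices are wired according to any noncrossing partition. Corollary~\ref{cor:mixing} gives relaxation time at most $32L^6$ for every $1\le q\le4$ and every such boundary condition. The bound holds for each choice of the couplings separately, so it applies to every realization of the random-bond ferromagnetic Potts model with $q\le4$. It applies in the same way to every realization of a random planar map.

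The case $N=2$ of Theorem~\ref{thm:circuits} needs no planarity. Consider the spin-$\frac12$ Heisenberg antiferromagnet on any bipartite graph, and replace its Gibbs operator by a Trotter product of $n$ two-site gates. In the loop representation of Aizenman and Nachtergaele~\cite{AN94}, each gate is a vertex of degree four with two allowed pairings, and each loop has weight two. Resampling one gate at a time therefore has relaxation time at most $4n^3$ at every temperature. Takahashi, Slezak and Crosson~\cite{TSC24} proved rapid mixing of a related loop chain when one side of the bipartite graph has bounded size. Their chain keeps the number of interactions fixed, and it is not covered by our theorem.

\section{Orientations and circuits}\label{sec:orient}

In this section and the next, $G$, $N$ and $\mu$ are as in Theorem~\ref{thm:circuits}, and we put
\[\rho=N/2\le1.\]
The support of $\mu$ is the product set $\Omega$ of all $P$ with $\lambda_w(P_w)>0$ for every $w$. All functions are defined on $\Omega$, and $\EE$ denotes expectation under $\mu$.

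\subsection{Sources and sinks.}
A vertex $w$ is a {\em self-contact} of $P$ if its two transitions lie on the same circuit. Otherwise it is a {\em contact} between two circuits. Let $\chi_w$ be the indicator that $w$ is a self-contact. Two distinct vertices $w,w'$ are {\em parallel} if they are contacts between the same two circuits, and $\iota(w,w')$ is the indicator of this event.

We call a function $Y$ {\em neutral at $w$} if $N^{X(P)}Y(P)$ does not depend on $P_w$. A neutral function stays neutral when it is multiplied by a function that does not depend on $P_w$. Summing first over $P_w$ in \eqref{eq:mu} shows that
\begin{equation}\label{eq:neutral}
 \EE\bigl(a(P_w)\,Y\bigr)=0\qquad\text{if $Y$ is neutral at $w$ and }\sum_\pi\lambda_w(\pi)a(\pi)=0.
\end{equation}

We need two families of neutral functions. For an edge $e$ of $G$, let $S_e$ be the circuit containing $e$, and let $s_w^e$ be the number of transitions at $w$ that lie on $S_e$. Define
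\[
 g_w^e:=\rho^{\chi_w}s_w^e.
\]
Thus $g_w^e$ is $0$, $1$ or $N$ according as $S_e$ passes through $w$ zero, one or two times.

Next let $o$ and $e$ be distinct edges, and cut both at their midpoints. Put $b=2$ if $S_o=S_e$ and $b=1$ otherwise. The cuts produce two open trails $\alpha$ and $\beta$, and leave $X+b-3$ circuits intact. For distinct vertices $w,w'$, let $J(w,w')$ be the number of ways to choose a transition at $w$ and a transition at $w'$ so that one lies on $\alpha$ and the other on $\beta$. Define
\[
 K(w,w'):=b\,\rho^{\chi_w+\chi_{w'}+\iota(w,w')}J(w,w').
\]

\begin{lemma}\label{lem:neutral}
The function $g_w^e$ is neutral at $w$, and $K(w,w')$ is neutral at both $w$ and $w'$.
\end{lemma}

\begin{proof}
Let $A=\{w,w'\}$, and fix the pairings outside $A$. Count the ways to mark every half-edge {\em in} or {\em out} subject to the following rules.
\begin{enumerate}
\item Both half-edges of each cut edge are out, and every other edge has one half-edge of each kind.
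\item Every transition at a vertex outside $A$ has one half-edge of each kind.
\item Every vertex of $A$ has three half-edges out and one in.
\end{enumerate}
The rules do not mention the pairings in $A$, so the count does not depend on them.

Now choose any pairings in $A$. Rule (3) says that at each vertex of $A$ one transition is a {\em source}, with both half-edges out, while the other has one half-edge of each kind. Both ends of $\alpha$ are directed into a cut, and no transition has both half-edges in. Hence $\alpha$ contains exactly one source, and the position of that source determines its marking. The same holds for $\beta$. This accounts for both sources, so each intact circuit is directed consistently in one of two ways. The count is therefore
\[2^{X+b-3}J(w,w')=\tfrac14\cdot2^Xb\,J(w,w').\]
If we take $A=\{w\}$ and cut only $e$, the same argument gives the count $2^{X-1}s_w^e$.

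To pass from $2$ to $N$, form a graph whose vertices are the circuits of $P$, with an edge for each vertex of $A$ joining the circuits through its two transitions. Let $\kappa(A)$ be its number of components. Equivalently, $\kappa(A)$ counts the classes obtained by joining half-edges of $G$ that lie in the same edge, in the same transition outside $A$, or at the same vertex of $A$. So $\kappa(A)$ does not depend on the pairings in $A$. A self-contact gives a loop in this graph and parallel contacts give parallel edges, so
\[
 \kappa(\{w\})=X-1+\chi_w,\qquad
 \kappa(\{w,w'\})=X-2+\chi_w+\chi_{w'}+\iota(w,w').
\]
Since $N^X=2^X\rho^X$, we obtain
\[
 N^Xg_w^e=2^Xs_w^e\cdot\rho^{\kappa(\{w\})+1},\qquad
 N^XK(w,w')=2^Xb\,J(w,w')\cdot\rho^{\kappa(\{w,w'\})+2}.
\]
In each product, neither factor depends on the pairings in $A$.
\end{proof}

\subsection{The medial graph.}\label{subsec:medial}
Let $\Gamma=(V,E)$ be a connected plane graph. Its {\em medial graph} $G$ has a vertex at the midpoint of each edge of $\Gamma$, and an edge for each corner formed by consecutive edge-ends around a vertex of $\Gamma$. We identify the vertices of $G$ with the edges of $\Gamma$. There are two noncrossing pairings at $w\in E$. We call the one whose transitions run along the two sides of $w$ {\em open}, and the one whose transitions cut across $w$ {\em closed}. A choice of noncrossing pairings is then a configuration $\omega\subseteq E$, and its circuits are the boundary curves of a thin neighborhood of $(V,\omega)$. By Euler's formula, a component with $i$ vertices and $j$ edges has $j-i+2$ boundary curves. Hence
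\begin{equation}\label{eq:euler}
 X(\omega)=2k(\omega)+|\omega|-|V|.
\end{equation}
It follows that $\mu$ is the random-cluster measure with $q=N^2$ when
\begin{equation}\label{eq:dictionary}
 \lambda_w(\text{open})=\frac{p_w}{p_w+N(1-p_w)}.
\end{equation}
This is the classical loop representation -- see~\cite{BKW76,Gri06}. If $\lambda_w$ is a point mass, the edge $w$ is deleted or contracted.

\begin{lemma}\label{lem:planar}
In a planar model the following hold.
\begin{enumerate}
\item A closed edge $w$ is a self-contact if and only if its ends are connected in $\omega\setminus\{w\}$. An open edge $w$ is a self-contact if and only if its ends are not connected in $\omega\setminus\{w\}$.
\item Parallel contacts are both open or both closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing the pairing at a contact merges two circuits and lowers $X$ by one. Changing the pairing at a self-contact cannot lower $X$. By \eqref{eq:euler}, changing the state of $w$ changes $X$ by $\pm1$, and the sign is positive in exactly the two cases listed in (1).

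For (2), suppose $w$ is open, $w'$ is closed, and they are parallel. Since $w'$ is a contact, its ends are not connected in $\omega$. Closing $w$ merges the two circuits through $w'$, making $w'$ a self-contact. By (1) its ends are then connected in $\omega\setminus\{w\}$, a contradiction.
\end{proof}

We also use the FKG inequality~\cite{FKG71} -- see~\cite[Chapter~3]{Gri06}. It states that for $q\ge1$, any two increasing functions of $\omega$ have nonnegative covariance under the random-cluster measure. This remains true after conditioning on the states of any set of edges, since the conditional measure is a random-cluster measure on a minor of $\Gamma$.

\section{Proof of Theorem~\ref{thm:circuits}}\label{sec:proof}

The main step is to bound the part of the variance that is revealed by smoothing a single vertex.

\begin{proposition}\label{prop:one}
For every vertex $v$ of $G$ and every function $f$,
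\[\Var\bigl(\EE(f\mid P_v)\bigr)\le4n\cdot\cE(f).\]
\end{proposition}

Fix $v$ and $f$, and put $h=\EE(f\mid P_v)-\EE(f)$. Then $h$ is a function of $P_v$ with mean zero, and the left side above is $\EE(h^2)=\EE(hf)$. In the planar case $P_v$ takes at most two values. Replacing $f$ by $-f$ if necessary, we assume in that case that $h$ is an increasing function of $\omega$. Fix an edge $o$ incident with $v$, and write $S=S_o$ and $g_w=g_w^o$.

\subsection{Smoothing along a circuit.}
Follow $S$, starting along $o$ towards $v$. Let $w_1=v,w_2,w_3,\dots$ be the distinct vertices met, in order of first visit. The pairings at $w_1,\dots,w_t$ determine the walk until it either closes up or reaches a new vertex. A {\em history} is an event
\[H=\{P_{w_1}=\pi_1,\dots,P_{w_t}=\pi_t\}\subseteq\Omega\]
that arises in this way, and we include the history $\Omega$ with $t=0$. A history is either {\em complete}, in which case it determines $S$, or it has a {\em next vertex} $w=w_{t+1}$. In the second case $\one_H$ does not depend on $P_w$, and $w$ lies on $S$ throughout $H$, so that $g_w\ge1$ on $H$.

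We define a function $U_H$ on each history $H$, starting from $U_\Omega=h$. Suppose $H$ has next vertex $w$. For each pairing $\pi$ with $\lambda_w(\pi)>0$, let $H'=H\cap\{P_w=\pi\}$ and set
\begin{equation}\label{eq:recursion}
 u(H,\pi):=\frac{\EE(U_H\mid H')}{\EE(g_w\mid H')},\qquad
 U_{H'}:=U_H-u(H,\pi)\,g_w.
\end{equation}
By construction, $\EE(U_H\mid H)=0$ for every history $H$. If $w$ lies on $S$, define the {\em weight} $u_w=u(H,P_w)$, where $H$ is the history at the moment $w$ is first reached. If $w$ does not lie on $S$, put $u_w=0$.

\begin{lemma}\label{lem:flow}
The weights have the following properties.
\begin{enumerate}
\item $h=\sum_wu_wg_w$ at every point of $\Omega$.
\item If $Y$ is neutral at $w$, then $\EE(u_wY)=0$.
\item If $w\ne w'$ and $Y$ is neutral at both $w$ and $w'$, then $\EE(u_wu_{w'}Y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a complete history $H$ we have $U_H=h-\sum_wu_wg_w$. This history determines $P_v$, every $u_w$, and the number of times $S$ passes through each vertex. So $U_H$ is constant on $H$. It has conditional mean zero, which proves (1).

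Now let $H$ have next vertex $w$. Since $g_w$ is neutral at $w$, there is a number $M>0$ such that $\EE(g_w\one_H\one_{\{P_w=\pi\}})=M\lambda_w(\pi)$ for every $\pi$. By \eqref{eq:recursion},
\[
 M\sum_\pi\lambda_w(\pi)\,u(H,\pi)=\sum_\pi\EE\bigl(U_H\one_H\one_{\{P_w=\pi\}}\bigr)=\EE(U_H\one_H)=0.
\]
If $Y$ is neutral at $w$, then so is $\one_HY$, and \eqref{eq:neutral} gives
\begin{equation}\label{eq:history}
 \EE(\one_Hu_wY)=0.
\end{equation}
The histories with next vertex $w$ partition the event that $w$ lies on $S$. Summing \eqref{eq:history} over them proves (2).

For (3), the product $u_wu_{w'}$ vanishes unless both vertices lie on $S$. The event that $S$ reaches $w'$ and later reaches $w$ for the first time is a disjoint union of histories with next vertex $w$. On each of them $u_{w'}$ is constant, so each contributes zero by \eqref{eq:history}. The opposite order is handled in the same way.
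\end{proof}

\subsection{The signs of the weights.}
The following lemma and Lemma~\ref{lem:planar}(2) are the only uses of planarity.

\begin{lemma}\label{lem:signs}
In a planar model with $N\ge1$, we have $u_w\ge0$ if $w$ is open and $u_w\le0$ if $w$ is closed.
\end{lemma}

\begin{proof}
We show by induction on the length of $H$ that $U_H$ is an increasing function of $\omega\in H$. This holds for $U_\Omega=h$. Suppose it holds for a history $H$ with next vertex $w$.

If $\lambda_w$ is a point mass, then $u(H,\pi)=0$ and $U_H$ is unchanged. Otherwise, apply the FKG inequality conditionally on $H$ to $U_H$ and the indicator that $w$ is open. Since $\EE(U_H\mid H)=0$, it gives
\[
 \EE(U_H\mid H,\ w\text{ open})\ \ge\ 0\ \ge\ \EE(U_H\mid H,\ w\text{ closed}).
\]
By \eqref{eq:recursion}, $u(H,\text{open})\ge0\ge u(H,\text{closed})$, as the lemma claims.

It remains to check that $U_{H'}$ is increasing. On $H$ the vertex $w$ lies on $S$, so $g_w=1+(N-1)\chi_w$ with $N-1\ge0$. If $w$ is open, then $\chi_w$ is a decreasing function on $H'$ by Lemma~\ref{lem:planar}(1), and $u(H,\pi)\ge0$. If $w$ is closed, then $\chi_w$ is increasing on $H'$, and $u(H,\pi)\le0$. In both cases $-u(H,\pi)g_w$ is increasing, and hence so is $U_{H'}$.
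\end{proof}

\subsection{A second moment estimate.}

\begin{lemma}\label{lem:energy}
We have $\sum_w\EE\bigl((u_wg_w)^2\bigr)\le4n\,\EE(h^2)$.
\end{lemma}

\begin{proof}
Put $z_w=\rho^{\chi_w}u_w$. For a trail $\gamma$, let $z(\gamma)$ be the sum over the transitions of $\gamma$ of the value of $z$ at the vertex of that transition. For every edge $e$,
\begin{equation}\label{eq:trailsum}
 z(S_e)=\sum_wz_ws_w^e=\sum_wu_wg_w^e.
\end{equation}
In particular $z(S)=h$, by Lemma~\ref{lem:flow}(1).

Fix an edge $e\ne o$, and let $\alpha,\beta,b,J,K$ be as in Section~\ref{sec:orient}. Let $W_e$ be the set of vertices with one transition on $\alpha$ and the other on $\beta$. We claim that
\begin{equation}\label{eq:claim}
 \EE\Bigl(b\sum_{w\in W_e}z_w^2\Bigr)\le\EE(h^2).
\end{equation}
By Lemmas~\ref{lem:neutral} and~\ref{lem:flow}(3), summing over ordered pairs of distinct vertices,
\begin{equation}\label{eq:zero}
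 0=\EE\Bigl(\sum_{w\ne w'}u_wu_{w'}K(w,w')\Bigr)
  =\EE\Bigl(b\sum_{w\ne w'}\rho^{\iota(w,w')}z_wz_{w'}J(w,w')\Bigr).
\end{equation}
Removing the factor $\rho^{\iota(w,w')}$ does not decrease any term. Indeed, if $N=2$ then $\rho=1$. In the planar case, parallel contacts have the same state by Lemma~\ref{lem:planar}(2), so $z_wz_{w'}\ge0$ for every parallel pair by Lemma~\ref{lem:signs}, and $\rho\le1$. Expanding the product $z(\alpha)z(\beta)$ gives
\[
 \sum_{w\ne w'}z_wz_{w'}J(w,w')=2z(\alpha)z(\beta)-2\sum_{w\in W_e}z_w^2.
\]
Therefore \eqref{eq:zero} implies
\begin{equation}\label{eq:diagonal}
 \EE\Bigl(b\sum_{w\in W_e}z_w^2\Bigr)\le\EE\bigl(b\,z(\alpha)z(\beta)\bigr).
\end{equation}

We next bound the right side. If $S_e\ne S$, then $b=1$ and the two trails are $S$ and $S_e$, so $b\,z(\alpha)z(\beta)=h\,z(S_e)$. If $S_e=S$, then $b=2$ and $z(\alpha)+z(\beta)=h$, so
\[b\,z(\alpha)z(\beta)\le h^2/2\le h^2=h\,z(S_e).\]
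By \eqref{eq:trailsum}, the right side of \eqref{eq:diagonal} is thus at most $\sum_w\EE(h\,u_wg_w^e)$. For $w\ne v$ the function $h\,g_w^e$ is neutral at $w$, since $h$ depends only on $P_v$. These terms vanish by Lemma~\ref{lem:flow}(2). For $w=v$, the first step of \eqref{eq:recursion} gives $u_v=h/\EE(g_v\mid P_v)$. Also $g_v^e\in\{0,g_v\}$, since $v$ lies on $S$. Hence
\[
 \EE(h\,u_vg_v^e)\le\EE\Bigl(\frac{h^2g_v}{\EE(g_v\mid P_v)}\Bigr)=\EE(h^2).
\]
This proves \eqref{eq:claim}.

Finally, fix $P$ and a vertex $w$ on $S$. If $w$ is a contact, let $e$ be an edge of the other circuit through $w$. Then $w\in W_e$, $b=1$ and $(u_wg_w)^2=z_w^2$. If $w$ is a self-contact, let $e$ be the edge by which $S$, followed from $o$, leaves $w$ after its first visit. Then $e\ne o$, $w\in W_e$, $b=2$ and $(u_wg_w)^2=4z_w^2$. In both cases we have found $e\ne o$ with $w\in W_e$ and $(u_wg_w)^2\le2bz_w^2$. Vertices off $S$ have $u_w=0$. Since $G$ has $2n$ edges, summing \eqref{eq:claim} over all $e\ne o$ proves the lemma.
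\end{proof}

\subsection{Proof of Theorem~\ref{thm:circuits}.}
We first prove Proposition~\ref{prop:one}. Let $\EE_wf$ be the conditional expectation of $f$ given all pairings other than $P_w$. The function $g_w\,\EE_wf$ is neutral at $w$. Lemma~\ref{lem:flow}(1) and (2) therefore give
\[
 \EE(h^2)=\EE(hf)=\sum_w\EE\bigl(u_wg_w\,(f-\EE_wf)\bigr).
\]
We have $\sum_w\EE\bigl((f-\EE_wf)^2\bigr)=\cE(f)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:energy},
\[
 \EE(h^2)\le\bigl(4n\,\EE(h^2)\bigr)^{1/2}\,\cE(f)^{1/2}.
\]
Thus $\EE(h^2)\le4n\,\cE(f)$, which is Proposition~\ref{prop:one}.

Now list the vertices as $v_1,\dots,v_n$, and smooth them in this order. Let $\mathcal F_i$ be generated by $P_{v_1},\dots,P_{v_i}$, and put $f_i=\EE(f\mid\mathcal F_i)$. Conditioning on $\mathcal F_{i-1}$ replaces $\lambda_{v_1},\dots,\lambda_{v_{i-1}}$ by point masses. The resulting measure again satisfies the hypotheses of the theorem, and it has the same conditional variances $\Var_{v_j}f$ for $j\ge i$. Applying Proposition~\ref{prop:one} to this measure at $v_i$, and then averaging, gives
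\[
 \EE\bigl((f_i-f_{i-1})^2\bigr)\le4n\sum_{j\ge i}\EE(\Var_{v_j}f)\le4n\,\cE(f).
\]
The martingale differences $f_i-f_{i-1}$ are orthogonal and sum to $f-\EE(f)$. Hence $\Var f\le4n^2\,\cE(f)$.\qed

\section{Dynamics and algorithms}

\subsection{Proof of Theorem~\ref{thm:main}.}
If $\Gamma$ is connected, embed it in the plane, put $N=\sqrt q$, and define $\lambda$ by \eqref{eq:dictionary}. The medial graph has $m$ vertices and $\mu=\varphi$, so the theorem is the planar case of Theorem~\ref{thm:circuits}.

In general, $\varphi$ is the product of the measures on the components of $\Gamma$. By the Efron--Stein inequality, $\Var f$ is at most the sum over components of the expected variance of $f$ given the edges outside that component. Apply the connected case to each term.\qed

\subsection{Proof of Corollary~\ref{cor:mixing}.}
The transition operator of the heat-bath dynamics is an average of $m$ orthogonal projections. It is positive semidefinite and has Dirichlet form $\cE(f)/m$. By Theorem~\ref{thm:main} its spectral gap is at least $1/(4m^3)$.

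Given the other edges, $e$ is open with probability $\theta_ep_e$, where
\[
 \theta_e=\begin{cases}1&\text{if the ends of $e$ are connected in }\omega\setminus\{e\},\\
 1/(p_e+q(1-p_e))&\text{otherwise.}\end{cases}
\]
In both cases
\begin{equation}\label{eq:finite}
 p_e/q\le\theta_ep_e\le p_e\qquad\text{and}\qquad1-p_e\le1-\theta_ep_e\le q(1-p_e).
\end{equation}
So for each state of $e$, its largest and smallest conditional probabilities differ by a factor at most $q$.

With probability at least $1-\delta/2$, every edge is picked in the first $\lceil m\log(2m/\delta)\rceil$ steps. Condition on a sequence of picks with this property. By considering the last update of each edge, the probability of reaching a configuration $\eta$ is at most the product over edges of the largest conditional probability of its state in $\eta$. By the chain rule, $\varphi(\eta)$ is at least the product of the smallest ones. The distribution reached thus has density at most $q^m\le4^m$ with respect to $\varphi$, and this density is within $2^m$ of the constant function $1$ in $L^2(\varphi)$. After $t$ more steps the total variation distance is at most $2^{m-1}\exp(-t/(4m^3))$. This is at most $\delta/2$ when $t\ge4m^3(m\log2+\log(1/\delta))$, which proves (1).

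For (2) we follow Ullrich's comparison~\cite{Ull14}. In the Edwards--Sokal coupling~\cite{ES88}, a Potts coloring $\sigma$ is obtained from $\omega$ by giving each component an independent uniform color from $\{1,\dots,q\}$. Given $\sigma$, the monochromatic edges $e$ are open independently with probabilities $p_e$, and the other edges are closed. The Swendsen--Wang dynamics alternates these two resampling steps. Viewed on configurations or on colorings it has the same nonzero eigenvalues, and on configurations its Dirichlet form is $\EE(\Var(f\mid\sigma))$.

Fix an edge $e$, and let $\Delta=f(\omega\cup\{e\})-f(\omega\setminus\{e\})$. Given $\omega\setminus\{e\}$, the edge $e$ is monochromatic with probability $\theta_e$. Further conditioning can only lower an expected conditional variance, so by \eqref{eq:finite},
\begin{align*}
 \EE\bigl(\Var(f\mid\sigma)\bigr)
 &\ge\EE\bigl(\Var(f\mid\sigma,\ \omega\setminus\{e\})\bigr)
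  =\EE\bigl(\theta_ep_e(1-p_e)\Delta^2\bigr)\\
 &\ge\frac1q\,\EE\bigl(\theta_ep_e(1-\theta_ep_e)\Delta^2\bigr)
  =\frac1q\,\EE(\Var_ef).
\end{align*}
Averaging over $e$ and using Theorem~\ref{thm:main} gives $\EE(\Var(f\mid\sigma))\ge\Var f/(4qm^3)$.\qed

\subsection{Proof of Corollary~\ref{cor:fpras}.}
We use the standard reduction of counting to sampling~\cite{JVV86}. Let $\eta=\{e:p_e>1/2\}$, and list the edges as $e_1,\dots,e_m$. Let $r_i$ be the probability that $\omega$ agrees with $\eta$ on $e_i$, given that it agrees on $e_1,\dots,e_{i-1}$. Then
\[
 Z=\frac{q^{k(\eta)}\prod_{e\in\eta}p_e\prod_{e\notin\eta}(1-p_e)}{r_1r_2\cdots r_m},
\]
and $r_i\ge1/8$ by \eqref{eq:finite}. Each conditional measure is a random-cluster measure on a minor of $\Gamma$, which is planar, so it can be sampled by Corollary~\ref{cor:mixing}(1).

Let $0<\delta<1$, and let $c>0$ be a small absolute constant. Estimate each $r_i$ from $O(m^2\delta^{-2}\log(2m))$ independent samples, each drawn within total variation distance $c\delta/m$. By Hoeffding's inequality, with probability at least $3/4$ all the estimates have relative error at most $\delta/(4m)$. This gives $Z$ within a factor $1\pm\delta$, in time polynomial in the input size and $1/\delta$.

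Finally, take $q=(x-1)(y-1)$ and $p_e=1-1/y$ for all $e$. The subset expansion of the Tutte polynomial gives
\[
 T_\Gamma(x,y)=y^m(x-1)^{-k(E)}(y-1)^{-|V|}\cdot Z,
\]
which proves the second assertion.\qed

\section{Concluding remarks}

$\bullet$ The hypothesis $q\le4$ enters the proof in an essential way only in the step after \eqref{eq:zero}, where each parallel pair carries the factor $\rho=\sqrt q/2$. For $q>4$ the correction from these pairs has the wrong sign. It would be interesting to turn this into a proof of Conjecture~\ref{conj:sharp}. The complexity of approximating $Z$ on planar graphs for $q>4$ remains open.

$\bullet$ The hypothesis $q\ge1$ and planarity serve to give parallel contacts weights of the same sign. We do not know whether Theorem~\ref{thm:circuits} holds for all $4$-regular graphs when $1<N<2$. On the torus two circuits can touch on both sides, so Lemma~\ref{lem:planar}(2) can fail, and graphs of bounded genus would be a natural next case.

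$\bullet$ We do not expect the exponent in Theorem~\ref{thm:main} to be sharp. One factor of $m$ comes from summing \eqref{eq:claim} over all positions of the second cut, and the other from smoothing all the vertices in turn. It seems plausible that $\Var f\le Cm\cdot\cE(f)$ for an absolute constant $C$.

\section*{AI Declaration}
This paper, including its proofs, was produced by an AI system.

\end{document}
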